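\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\QZ}{\Q_p/\Z_p}
\newcommand{\fl}{\mathrm{fl}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{de}[equation]{Definition}
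\newtheorem{rem}[equation]{Remark}

\title{Torsion zero-cycles on singular K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chow group of zero-cycles of every singular K3 surface over $\Q$ has finite torsion subgroup. This remains true over all ring class fields of the associated imaginary quadratic field and, under a local hypothesis at one prime, over totally real and CM fields. Over $\Q$, the primes dividing the order of this group are bounded independently of the surface; for diagonal quartics they are at most $5$. We also obtain, for every prime $p$, the Bloch-Kato conjecture on the image of the $p$-adic regulator on $\CH^2(X,1)$. The finiteness theorem and the result on the regulator hold for diagonal sextic surfaces as well.
\end{abstract}

\maketitle

\section{Introduction}

The Chow groups of a smooth projective variety over a number field are conjectured to be finitely generated. For divisors this follows from the theorems of Mordell-Weil and N\'eron-Severi. For zero-cycles on a surface $X$, even the finiteness of the torsion subgroup $\CH_0(X)_{tors}$ is an open problem in general. It was proved by Colliot-Th\'el\`ene and Raskind \cite{CTR} and by Salberger \cite{Sal} when the geometric genus $p_g$ is zero, and Charles and Pirutka \cite{CP} have studied uniform bounds in that case. When $p_g>0$ the question depends on the arithmetic of the transcendental part of $H^2$, and its analogue over $p$-adic fields has a negative answer \cite{AS}.

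The known approach goes back to Mildenhall \cite{Mi}, Flach \cite{Fl} and Langer-Saito \cite{LS}. One fixes a prime $p$ and proceeds in three steps.

1) One writes the $p$-primary part $\CH_0(X)\{p\}$ as the quotient of a subgroup of $H^3(X,\QZ(2))$ by the image of the higher Chow group $\CH^2(X,1)$.

2) One shows by a local study that this subgroup is essentially contained in a Selmer group.

3) One constructs enough elements of $\CH^2(X,1)$ to fill the divisible part of that Selmer group.

In this way the finiteness of $\CH_0(X)\{p\}$ was obtained, for primes $p\geq 5$ and sometimes under further restrictions, for self-products of elliptic curves \cite{LS}, \cite{LR}, for the elliptic modular surface of level $4$ over $\Q$ \cite{La}, and by Otsubo \cite{Ot} for the Fermat quartic over $\Q$ and $\Q(\sqrt{-1})$. Saito and Sato \cite{SS} proved that, for $p\geq 5$ and given a regular model which is semistable at $p$, it follows from the conjecture of Bloch and Kato on the image of the $p$-adic regulator. These theorems leave out the primes $2$ and $3$. To bound the whole torsion subgroup one has to treat every prime, and to prove that $\CH_0(X)\{p\}$ is zero for almost all of them.

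\medskip
We do so here for all singular K3 surfaces over $\Q$, that is, those of geometric Picard number $20$, and over a large class of ground fields. Let us fix some notations. In this introduction, $X$ is either a singular K3 surface over $\Q$ or a diagonal sextic
$$a_0x_0^6+a_1x_1^6+a_2x_2^6+a_3x_3^6=0,\qquad a_i\in\Q^\times .$$
The first class contains the diagonal quartics. The surfaces of the second class are of general type, with $p_g=10$. There is an imaginary quadratic field $K$ such that the transcendental part of $H^2(\overline X,\Qpb(1))$ is the sum of the representations induced by $r=p_g$ Hecke characters $\varphi_1,\dots,\varphi_r$ of $K$ (see Section \ref{sectType}).

Let $R$ be a \emph{ring class extension} of $K$, by which we mean a finite abelian extension whose characters are trivial on $\bA_\Q^\times$. Let $M$ be a CM field which contains $K$ and is Galois over $\Q$. The choices $R=K$ and $M=K$ are allowed. We consider the two hypotheses:

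\medskip
\begin{itemize}
\item[(Odd)] The degree $[M:K]$ is odd.
\item[(SC)] There is a prime $q$ with the following two properties. The decomposition groups at $q$ in $\Gal(M/\Q)$ contain an element $\iota$ of order $2$ which is central in $\Gal(M/\Q)$ and acts non-trivially on $K$. The characters $\varphi_j\circ N_{MR/K}$ have non-trivial local components at all places above $q$.
\end{itemize}

\begin{thm}\label{thmA}
Assume (Odd) or (SC). Then $\CH_0(X_k)_{tors}$ is finite for every subfield $k$ of $MR$.
\end{thm}

For $M=K$ there is no hypothesis. Thus $\CH_0(X_k)_{tors}$ is always finite if $k$ is $\Q$, a ring class field of $K$, or a compositum of quadratic fields (such a compositum lies in a ring class field). Here is an example in which (SC) is used.

\begin{cor}\label{corFermat}
Let $X$ be the Fermat quartic surface and let $k$ be a totally real or CM field in which $2$ is unramified, for instance a cyclotomic field of odd conductor. Then $\CH_0(X_k)_{tors}$ is finite.
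\end{cor}

Our proof of the vanishing of $\CH_0(X_k)\{p\}$ does not exclude the primes of bad reduction, nor those dividing the order of a Tate-Shafarevich group. This has the following consequence.

\begin{thm}\label{thmB}
(i) There is a constant $p_0$ such that $\CH_0(X)\{p\}=0$ for every singular K3 surface $X$ over $\Q$ and every prime $p>p_0$.

(ii) Let $X$ be the surface $a_0x_0^4+a_1x_1^4+a_2x_2^4+a_3x_3^4=0$ over $\Q$, where the $a_i$ are non-zero integers. Then $\CH_0(X)\{p\}=0$ for all $p\geq 7$, and also for $p\in\{3,5\}$ if $p\nmid a_0a_1a_2a_3$.
\end{thm}

We also establish the relevant case of the Bloch-Kato conjecture \cite[Conjecture 5.3]{BK}, which is called {\bf H1} in \cite{SS}. For a number field $k$, we write $H^1_g(k,-)$ for the space of classes which are unramified almost everywhere and satisfy the local condition $H^1_g$ above $p$.

\begin{thm}\label{thmC}
Under the hypotheses of Theorem \ref{thmA}, and for every prime $p$, the image of the regulator
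$$\CH^2(X_k,1)\otimes\Q_p\longrightarrow H^1(k,H^2(\overline X,\Q_p(2)))$$
is equal to $H^1_g(k,H^2(\overline X,\Q_p(2)))$.
\end{thm}

Let us say what has to be added to the three steps above. Over a field containing $K$, the whole of $H^2$ consists of Tate classes at almost every place lying above a prime inert in $K$, and each of these classes must be realized as the boundary of an element of $\CH^2(X,1)$. The elements of Mildenhall and Flach only produce the graph of Frobenius, whose transcendental part is zero at such a place. We therefore descend to a totally real field, depending on the place, over which Frobenius acts by a reflection, and we reach its two eigenlines by quadratic twists. Over that field we use Hecke correspondences on a Shimura curve, a quotient of two differential forms taking the place of a modular unit. (Flach classes attached to Shimura curves over $\Q$ are used for another purpose by Wang \cite{Wa}.) For the local study at $p$ we replace the syntomic methods of \cite{LS} and \cite{SS} by an argument with extensions of $p$-divisible groups, which applies to every prime and is exact when the ramification index is less than $p-1$.

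\begin{rem}
The hypotheses (Odd) and (SC) serve only to ensure that certain Hilbert modular forms occur on a Shimura curve. We do not treat arbitrary number fields, and we prove nothing about the rank of $\CH_0(X_k)$.
\end{rem}

Section 2 sets up the formalism of torsion cycles, regulators and boundaries for our surfaces. Section 3 contains the local study at $p$. In Section 4 we construct the higher Chow cycles, first over totally real fields and then over $MR$. In Section 5 we compute the Selmer groups and prove the statements of this introduction.

\tableofcontents

\section{The formalism of torsion cycles}

We fix $\Qb\subset\C$ and write $G_F$ for the absolute Galois group of a field $F$. By a surface we mean a smooth projective geometrically connected surface over a field of characteristic zero, with torsion-free geometric cohomology. Cohomology is \'etale unless otherwise indicated.

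\subsection{Bloch's exact sequence}\label{sectBloch}
Let $Y$ be a surface over $F$. The group $\CH^2(Y,1)$ consists of the finite sums $\sum(C_i,f_i)$, where $C_i\subset Y$ is an integral curve, $f_i\in F(C_i)^\times$ and $\sum\dv f_i=0$, taken modulo tame symbols. Let $N(Y)\subset H^3(Y,\QZ(2))$ be the subgroup of classes which vanish outside a curve. By the work of Bloch and Merkurjev-Suslin (see \cite{Su}, \cite{CTR}), the maps
\begin{equation}\label{inj}
\CH^2(Y,1)/p^n\longrightarrow H^3(Y,\Z/p^n(2))
\end{equation}
are injective, and there is an exact sequence
\begin{equation}\label{bloch}
0\to \CH^2(Y,1)\otimes\QZ\to N(Y)\to \CH_0(Y)\{p\}\to 0 .
\end{equation}
Since $N(Y)$ is the motivic cohomology group of degree $3$ with coefficients $\QZ(2)$, all of this is compatible with correspondences between surfaces, base change and norms. Let $N^0(Y)\subset N(Y)$ be the subgroup of classes which vanish on $\overline Y$. The Hochschild-Serre spectral sequence gives a map
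\begin{equation}\label{edge}
N^0(Y)\to H^1(F,H^2(\overline Y,\QZ(2))).
\end{equation}

\begin{lem}\label{awayp}
Let $F$ be a finite extension of $\Q_\ell$, with $\ell\neq p$, over which $Y$ has good reduction. Then the image of \eqref{edge} is contained in the image of $H^1(F,H^2(\overline Y,\Q_p(2)))$.
\end{lem}

\begin{proof}
Let $Y_s$ be the special fibre. By weights there are no non-zero unramified classes, so the residue identifies the target of \eqref{edge} with the Frobenius invariants of $H^2(\overline Y_s,\QZ(1))$. The residue in $H^2(Y_s,\QZ(1))$ of an element of $N(Y)$ vanishes at the generic point, hence comes from the divisible group $\Pic(Y_s)\otimes\QZ$. The image of \eqref{edge} therefore lies in the maximal divisible subgroup, which is the image of the rational cohomology.
\end{proof}

\subsection{Surfaces of type $K$}\label{sectType}
For a surface $Y$ over a number field, let $T(Y)\subset H^2(Y(\C),\Z(1))$ be the orthogonal complement of $\NS(\overline Y)$. The orthogonal projector $e_Y$ of $H^2$ onto $T(Y)_\Q$ is induced by a correspondence with rational coefficients, defined over the ground field.

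Let $K$ be an imaginary quadratic field, $E$ an elliptic curve over $\Qb$ with complex multiplication by $\cO_K$, and $B=E\times E$. The Weil pairing identifies the K\"unneth component $H^1\otimes H^1(1)$ of $B$ with $\End H_1(E)$, and $T(B)$ with the $K$-antilinear endomorphisms. We denote antilinear parts by a superscript $-$. The field of Hodge endomorphisms of $T(B)_\Q$ is $K$, and it acts by correspondences.

\begin{de}
A surface $X$ over $\Q$ is of type $K$ if $X(\C)$ is simply connected and $T(X)_\Q$ is an orthogonal sum $T_1\oplus\dots\oplus T_r$, where the projector onto each $T_j$ is induced by a correspondence over $\Q$, and each $T_j$ is isomorphic to $T(B)_\Q$ through a correspondence over $\Qb$.
\end{de}

\begin{lem}
A singular K3 surface over $\Q$ is of type $K$ for some $K$. A diagonal sextic over $\Q$ is of type $\Q(\sqrt{-3})$.
\end{lem}

\begin{proof}
By \cite{SI}, a singular K3 surface has over $\Qb$ a rational map of degree $2$ to the Kummer surface of a product of two isogenous CM elliptic curves. This gives the first assertion.

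For the second we use \cite{SK}. Under $\mu_6^4$, the primitive cohomology of the sextic is a sum of lines $V_b$, where $b\in\{1,\dots,5\}^4$ has sum $6$, $12$ or $18$, and $V_b$ is of type $(1,1)$ exactly when the sum is $12$. As $(\Z/6)^\times=\{\pm1\}$, the plane $V_b\oplus V_{-b}$ is rational and its projector in $\Q[\mu_6^4]$ is Galois invariant. So $T(X)_\Q$ is the sum of the ten planes with $\sum b_i=6$. Over $\Qb$ the surface is dominated by the square of the Fermat curve of degree $6$. The $H^1$ of this curve is in the same way a sum of rational planes with multiplication by $\Q(\sqrt{-3})$, so its Jacobian is isogenous to a power of $E$. Each of the ten planes therefore has a non-zero algebraic map to $T(B)_\Q$, which must be an isomorphism.
\end{proof}

From now on $X$ is any surface of type $K$; Theorems \ref{thmA} and \ref{thmC} will be proved in this generality. For a prime $p$ we put
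$$T=T(X)\otimes\Z_p,\qquad W=T\otimes\Q_p,\qquad V=W(1),\qquad A=\Hom(T,\mu_{p^\infty}).$$
By Poincar\'e duality, $W$ is self-dual and $A$ is the quotient of $H^2(\overline X,\QZ(2))$ by $\NS(\overline X)\otimes\mu_{p^\infty}$. It is also the quotient of $V$ by a lattice. We define $T_B$, $W_B$, $V_B$ and $A_B$ in the same way.

Since $\overline X$ has no cohomology in odd degree, we have $N^0(X_k)=N(X_k)$. If $k$ is a number field, the map $H^3(X_k,\Lambda)\to H^1(k,H^2(\overline X,\Lambda))$ has finite kernel for $\Lambda=\Z/p^n(2)$ or $\QZ(2)$, and it is bijective if $k$ is totally imaginary.

\begin{lem}\label{hecke}
For each $j$ there is an algebraic Hecke character $\varphi_j$ of $K$, of infinity type $x\mapsto x/\bar x$ and trivial on $\bA_\Q^\times$, such that $T_j\otimes\Qpb\cong\Ind_K^\Q\varphi_j$ for all $p$. Every element of $G_\Q\smallsetminus G_K$ acts on $T$ as an involution.
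\end{lem}

\begin{proof}
Let $\alpha\colon T_j\to T(B)_\Q$ be an algebraic isomorphism and let $\sigma\in G_K$ correspond to a finite id\`ele $s$. By the main theorem of complex multiplication, the map induced by $\sigma$ from the adelic Tate module of $E$ to that of ${}^\sigma E$ is $s^{-1}$ followed by a quasi-isogeny. Conjugation by $s^{-1}$ acts on antilinear endomorphisms by $\bar s/s$, and ${}^\sigma\alpha$ is again an isomorphism of rational Hodge structures. Hence $\sigma$ acts on $T_j\otimes\bA_f$ by $\varphi_j(s)\bar s/s$ with $\varphi_j(s)\in K^\times$, and this defines $\varphi_j$. Complex conjugation exchanges the two Hodge types. So any $g\notin G_K$ acts on $T_j\otimes\Q_p$ by an antilinear isometry, that is, by a reflection. The transfer of $g$ to $G_K^{ab}$ is $g^2$, and these $g$ generate $G_\Q$, so $\varphi_j$ is trivial on $\bA_\Q^\times$.
\end{proof}

Let $k\supset K$ be a number field and $w$ a finite place of $k$. We write $t_w$ for twice the number of indices $j$ such that $\varphi_j\circ N_{k/K}$ has trivial component at $w$. The Weil-Deligne representation of a Hecke character at any finite place is given by its local component. Hence
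\begin{equation}\label{tw}
t_w=\dim W^{G_{k_w}}\quad\text{if } w\nmid p,\qquad t_w=\dim_{\Q_p} D_{cris}(W|_{G_{k_w}})^{\phi=1}\quad\text{if } w\mid p .
\end{equation}

The inverse of an algebraic isomorphism $T_j\to T(B)_\Q$ is a rational multiple of its transpose. Given $M$ and $R$, we may therefore choose data as in the following definition.

\begin{de}\label{datum}
A splitting datum consists of a finite Galois extension $k'$ of $\Q$ containing $MR$, a non-zero multiple $m$ of the discriminant of $K$, and integral correspondences $\alpha_j$ from $X$ to $B$ and $\beta_j$ from $B$ to $X$, for $1\le j\le r$, such that:
\begin{itemize}
\item the curve $E$, the $\alpha_j$, the $\beta_j$ and divisors generating $\NS(\overline X)$ are defined over $k'$, and $E$ has good reduction everywhere over $k'$;
\item on $H^2$ we have $\alpha_j=e_B\alpha_je_X$, $\beta_j=e_X\beta_je_B$, $\sum_j\beta_j\alpha_j=m\,e_X$ and $\alpha_i\beta_j=m\,\delta_{ij}e_B$.
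\end{itemize}
\end{de}

\subsection{Regulators and boundaries}\label{sectBoundary}
We denote by $r_p\colon\CH^2(X_k,1)\to H^1(k,V)$ the transcendental component of the $p$-adic regulator, and likewise for $B$. If $w\nmid p$, inertia at $w$ acts on $W$ through a finite group and $V^{G_{k_w}}=0$. The cup product with the Kummer class of a uniformizer is thus an isomorphism
\begin{equation}\label{kummer}
W^{G_{k_w}}\cong H^1(k_w,V).
\end{equation}

Let $w'$ be a finite place of $k'$, or of a finite extension of $k'$, and let $E_s$ be the geometric reduction of $E$ at $w'$. If $z=\sum(C_i,f_i)$ is an element of $\CH^2(B,1)$, the sum of the divisors of the $f_i$ on the smooth model of $B$ is a divisor on the special fibre. We let
$$\partial_{w'}z\in\End(E_s)_\Q^-$$
be the antilinear part of its middle K\"unneth component. The image of $\partial_{w'}$ is a finitely generated group, and $\partial_{w'}z=0$ for almost all $w'$. If $w'\nmid p$, the localization of $r_p(z)$ at $w'$ corresponds under \eqref{kummer} to the action of $\partial_{w'}z$ on the Tate module, up to a universal sign. This is the compatibility of the regulator with the localization sequences (see \cite{Fl}, \cite{LS}).

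For $k\subset k'$, a finite place $w$ of $k$ and $z\in\CH^2(X_k,1)$, we put $\partial_wz=(\partial_{w'}\alpha_jz)_{j,\,w'|w}$.

\begin{lem}\label{boundary}
Let $z\in\CH^2(X_k,1)\otimes\Qpb$.
\begin{itemize}
\item[(i)] If $w\nmid p$, the class $r_p(z)$ is trivial at $w$ if and only if $\partial_wz=0$.
\item[(ii)] If $k$ is totally imaginary and $r_p(z)=0$, then $\partial_wz=0$ for all $w$, including those above $p$.
\end{itemize}
\end{lem}

\begin{proof}
The point (i) holds because restriction to $k'_{w'}$, the map $(\alpha_j)\colon W\to W_B^r$ and the map $\End(E_s)\otimes\Q_p\to\End(V_pE)$ are injective. Applied with another prime, it shows that $\partial_w\circ e_X=\partial_w$ for all $w$. For (ii) we may assume that $z$ has coefficients in $\Q_p$. The full regulator of $e_Xz$ is zero. So there is a non-zero multiple of $e_Xz$, represented by $z'\in\CH^2(X_k,1)\otimes\Z_p$, whose class in $H^1(k,H^2(\overline X,\Z_p(2)))$ is zero. Then $z'$ has trivial class in $H^3(X_k,\Z/p^n(2))$ for all $n$, and by \eqref{inj} it is divisible by every power of $p$. Since $\partial_w\otimes\Z_p$ takes values in a finitely generated $\Z_p$-module, $\partial_wz'=0$.
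\end{proof}

Let $\ell$ be a prime. We say that an element of $\CH^2(X,1)$ or $\CH^2(B,1)$ over a number field is \emph{unramified outside $\ell$} if, for every $p$, its image by $r_p$ is trivial at all finite places prime to $p\ell$. This means that its boundaries vanish at the places prime to $\ell$. The property is preserved by correspondences, base change, norms and Galois conjugation.

\section{The local condition at $p$}

For a finite extension $F$ of $\Q_\ell$, we let $L(F,A)\subset H^1(F,A)$ be the image of $H^1_g(F,V)$, with the convention that $H^1_g=H^1$ if $\ell\neq p$. It is a divisible group. If $\ell=p$, it is by \cite[Proposition 3.8]{BK} the annihilator, for the Tate pairing, of the inverse image $H^1_e(F,T)$ of $H^1_e(F,W)$ in $H^1(F,T)$. The same notations apply to $B$.

\begin{pro}\label{localB}
Let $F$ be a finite extension of $\Q_p$, with ramification index $e$, over which $E$ is defined and has good reduction. There is an integer $c>0$ such that $c$ times the image of $N^0(B_F)$ in $H^1(F,A_B)$ is contained in $L(F,A_B)$. If $e<p-1$, one can take $c=1$.
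\end{pro}

We first prove two lemmas. Let $\mathcal E$ be the smooth model of $E$ over $\cO_F$ and $G=\mathcal E[p^\infty]$. In this section a subscript $0$ denotes the special fibre. Since $T_B\subset\End(T_pE)$, a class $s\in H^1(F,T_B)$ defines an extension of $T_pE$ by itself.

\begin{lem}\label{BT}
Let $s\in H^1_e(F,T_B)$. A non-zero multiple of $s$, and $s$ itself if $e<p-1$, is the class of an exact sequence of $p$-divisible groups over $\cO_F$
$$0\to G\to\mathcal G\to G\to 0$$
whose special fibre splits up to isogeny.
\end{lem}

\begin{proof}
The extension defined by $s$ is a lattice in a crystalline representation with Hodge-Tate weights $0$ and $1$. By \cite[Corollary 2.2.6]{Ki} and Tate's full faithfulness theorem, it comes from homomorphisms $G\to\mathcal G\to G$. If $e<p-1$, they form an exact sequence by \cite[Corollaire 3.3.6]{Ra}.

In general we use \cite[Proposition 2.2.2 and Theorem 2.2.7]{Ki}. These give an exact equivalence between such representations and Breuil-Kisin modules of height at most one up to isogeny, and an exact functor from these modules to $p$-divisible groups which is an equivalence up to isogeny. Our extension is described by a Frobenius matrix $\left(\begin{smallmatrix}P&Q\\0&P\end{smallmatrix}\right)$ of height at most one after inverting $p$, where $P$ is integral of height at most one. Multiplying $Q$ by a large power of $p$ makes the whole matrix integral of height at most one. We obtain an extension of $G'$ by $G'$, with $G'$ isogenous to $G$. Its push-out and pull-back along isogenies represent a multiple of $s$, up to a torsion class which a further multiple removes.

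Finally, $H^1_e$ is the kernel of the map $H^1_f\to D_{cris}/(1-\phi)D_{cris}$ which forgets the filtration. So the extension of isocrystals splits, and the last assertion follows from Dieudonn\'e theory.
\end{proof}

\begin{lem}\label{curve}
Let $\mathcal D$ be a proper flat curve over $\cO_F$ with generic fibre $D$. Let $(\lambda_n)$ be an element of $\varprojlim_n H^3_\fl(\mathcal D,\mu_{p^n})$ whose restriction to $\mathcal D_0$ has finite order. Then each $\lambda_n$ has trivial image in $H^3(D,\mu_{p^n})$.
\end{lem}

\begin{proof}
A proper curve over a finite field satisfies $H^2(\mathcal D_0,\mathbb G_m)=0$ \cite[\S5.6]{CTS}. Hence $\varprojlim H^3_\fl(\mathcal D_0,\mu_{p^n})$ is the Tate module of $H^3(\mathcal D_0,\mathbb G_m)$. It is torsion-free, so $\lambda_n$ vanishes on $\mathcal D_0$.

For a sheaf $\mathcal F$, write $\mathcal F\langle n\rangle$ for the complex $p^n\colon\mathcal F\to\mathcal F$ in degrees $0$ and $1$. The flat cohomology of $\mu_{p^n}$ is the \'etale cohomology of $\mathbb G_m\langle n\rangle$. Let $\mathcal U$ be the sheaf of units of the formal completion of $\mathcal D$, viewed on the \'etale site of $\mathcal D_0$, and let $\mathcal U^1$ be the kernel of the surjection $\mathcal U\to\mathbb G_m$. Restriction to the generic fibre factors as
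$$H^3_\fl(\mathcal D,\mu_{p^n})\to H^3(\mathcal D_0,\mathcal U\langle n\rangle)\to H^3(D^{an},\mu_{p^n})=H^3(D,\mu_{p^n}),$$
where we use the specialization morphism and the comparison theorem of \cite[Chapter 3]{Hu}. The sheaf $\mathcal U^1$ is a limit, with surjective transition maps, of successive extensions of coherent sheaves on $\mathcal D_0$. These have finite cohomology groups, which vanish in degrees at least $2$. Thus $H^i(\mathcal D_0,\mathcal U^1)=0$ for $i\geq2$, and $H^3(\mathcal D_0,\mathcal U^1\langle n\rangle)=0$. It follows that the middle group injects into $H^3_\fl(\mathcal D_0,\mu_{p^n})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{localB}]
Let $z\in N^0(B_F)$ have image $x\in H^1(F,A_B)$. As $H^1_e(F,T_B)$ is finitely generated, it suffices to show that $\langle x,s\rangle=0$ when $s$ is the class of an exact sequence as in Lemma \ref{BT}.

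Let $\mathcal B=\mathcal E\times\mathcal E$, and let $\tau_1,\tau_2\in H^1_\fl(\mathcal B,G[p^n])$ be the pull-backs of the torsor $p^n\colon\mathcal E\to\mathcal E$ by the two projections. Let $\delta$ be the connecting homomorphism of $0\to G[p^n]\to\mathcal G[p^n]\to G[p^n]\to0$. Using the Weil pairing, we put
$$\lambda_n=\delta(\tau_1)\cup\tau_2\in H^3_\fl(\mathcal B,\mu_{p^n}).$$
These classes are compatible as $n$ varies. There is a homomorphism $G_0\to\mathcal G_0$ lifting the multiplication by some $p^a$, so $p^a\lambda_n$ vanishes on $\mathcal B_0$ for all $n$. Lemma \ref{curve}, applied to Zariski closures in $\mathcal B$, shows that $\lambda_n$ vanishes on every closed curve $D\subset B_F$.

The class $z$ comes from $H^3_D(B_F,\Z/p^n(2))$ for some $D$ and $n$, and its cup product with $\lambda_n$ depends only on $\lambda_n|_D$. Hence $z\cup\lambda_n=0$ in $H^6(B_F,\Z/p^n(3))=\Z/p^n$. On the generic fibre, $\delta$ is up to sign the cup product with $s$, and $\tau_1\cup\tau_2$ induces the K\"unneth embedding of $\End(E[p^n])$ into $H^2(\overline B,\mu_{p^n})$. So $\lambda_n$ vanishes on $\overline B$ and its class in $H^1(F,H^2(\overline B,\mu_{p^n}))$ is $\pm s$. By the multiplicativity of the Hochschild-Serre spectral sequence, $\langle x,s\rangle=\pm z\cup\lambda_n=0$.
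\end{proof}

\begin{cor}\label{localX}
Let $k\subset k'$ and let $w$ be a finite place of $k$. There is an integer $c>0$ such that $c$ times the image of $N(X_k)$ in $H^1(k_w,A)$ lies in $L(k_w,A)$. One can take $c=1$ if $p\nmid m[k':\Q]$ and the ramification index of $p$ in $k'$ is less than $p-1$.
\end{cor}

\begin{proof}
Restrict to $k'_{w'}$ and apply $\alpha_j$. This gives elements of $N^0(B_{k'_{w'}})$, to which Proposition \ref{localB} or Lemma \ref{awayp} applies. Then apply $\beta_j$, sum over $j$ and corestrict. These operations preserve the subgroups $L$, and their composite is the multiplication by $m[k'_{w'}:k_w]$.
\end{proof}

\begin{rem}\label{line}
The kernel of $H^1(k_w,V)\to H^1(k_w,A)$ is a finitely generated $\Z_p$-module. So the corollary shows that a $\Q_p$-subspace of $H^1(k,V)$ whose image in $H^1(k,A)$ comes from $N(X_k)$ satisfies the condition $H^1_g$ above $p$. This applies in particular to the span of the regulators.
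\end{rem}

\section{Higher Chow cycles from Shimura curves}

\subsection{Motivic classes and statement of the results}
This section is devoted to the following theorem.

\begin{thm}\label{surj}
Assume (Odd) or (SC) and let $k=MR$. For a finite place $w$ of $k$, let $Z_w\subset\CH^2(X_k,1)$ be the subgroup of elements whose boundaries vanish at all places other than $w$. Then $\partial_w(Z_w)$ has rank $t_w$.
\end{thm}

Until the end of the section we fix a prime $\ell$ and a prime $p\neq\ell$, and Galois representations have coefficients in $\Qpb$.

\begin{de}
Let $U$ be a representation of $G_F$, where $F$ is a number field. A class in $H^1(F,U(1))$ is motivic if its restriction to some finite extension $F'$ is a sum of classes $h_*r_p(z)$, with $z\in\CH^2(B_{F'},1)$ unramified outside $\ell$ and $h\in\Hom_{G_{F'}}(W_B,U)$.

A place $v\mid\ell$ of $F$ is attained for $U$ if every element of $H^1(F_v,U(1))$ is the localization of a motivic class which is trivial at the other places above $\ell$.
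\end{de}

Motivic classes are stable under equivariant maps and restriction. They are stable under conjugation because the conjugates of $E$ are isogenous to $E$. They are therefore stable under corestriction and under the isomorphisms of Shapiro's lemma.

Let now $F$ be totally real and $L=KF$. We call \emph{dihedral} a representation $U=\Ind_L^F\varphi$, where $\varphi$ is an algebraic Hecke character of $L$ which is trivial on $\bA_F^\times$ and has the infinity type of $\varphi_1\circ N_{L/K}$. The elements of $G_F\smallsetminus G_L$ act on $U$ as involutions, and the twist of $U$ by a quadratic character is again dihedral. If $v\mid\ell$ is not split in $L$, then $H^1(F_v,U(1))\cong U^{G_{F_v}}$ is a line if $\varphi_v=1$ and is zero otherwise. We consider the condition

\medskip
\begin{itemize}
\item[(JL)] Either $[F:\Q]$ is odd, or $\varphi_{\mathfrak q}\neq1$ for some finite place $\mathfrak q$ of $F$ which is not split in $L$.
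\end{itemize}

\begin{pro}\label{real}
Let $U$ be a dihedral representation of $G_F$ satisfying (JL). Every place $v\mid\ell$ of $F$ which is not split in $L$ is attained for $U$.
\end{pro}

\subsection{The case of totally real fields}
We prove Proposition \ref{real}. We may assume that $\varphi_v=1$, and we first reduce to the case where $F\neq\Q$ and $v$ is inert in $L$.

If $v$ is inert, put $F''=F_v$. If $v$ is ramified, let $F''$ be the third quadratic extension of $F_v$ inside the compositum of $L_v$ and the unramified quadratic extension. By weak approximation, there is a totally real cubic extension $F'/F$ having a place $v'\mid v$ with completion $F''$, and in which $\mathfrak q$ splits completely if it is present. Then (JL) holds over $F'$ and $v'$ is inert in $KF'$. The corestriction $H^1(F'_{v'},U(1))\to H^1(F_v,U(1))$ is surjective, so $v$ is attained if $v'$ is. From now on, $F\ne\Q$ and $v$ is inert.

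\begin{lem}
We have $\varphi=\psi/\psi^c$ for an algebraic Hecke character $\psi$ of $L$ which is unramified at $v$ and whose infinity type is a CM type induced from $K$.
\end{lem}

\begin{proof}
Choose $\psi_0$ with such an infinity type, so that $\eta=\varphi\psi_0^c/\psi_0$ has finite order. As $\eta$ is trivial on $\bA_F^\times$, it extends to a homomorphism from $G_F$ to the normalizer $\C^\times\rtimes\Z/2$ of the diagonal torus of $\mathrm{PGL}_2(\C)$. By Tate's theorem \cite[\S6]{Se}, this lifts to $\mathrm{GL}_2(\C)$. The lift is induced from a finite order character $\eta_1$ with $\eta_1/\eta_1^c=\eta$, and we put $\psi=\psi_0\eta_1$. Since $\varphi_v=1$, the character $\psi_v$ factors through the norm to $F_v$. We can thus make it unramified by multiplying $\psi$ by $\chi\circ N_{L/F}$, for a finite order Hecke character $\chi$ of $F$.
\end{proof}

Let $f$ be the Hilbert newform of parallel weight two induced from $\psi$. It is unramified at $v$, with Hecke eigenvalue $0$ because $v$ is inert. If $[F:\Q]$ is even, it is supercuspidal at $\mathfrak q$. It therefore transfers to a quaternion algebra over $F$ which is split at exactly one infinite place and at all finite places except possibly $\mathfrak q$.

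Let $Y$ be the corresponding Shimura curve over $F$, for a level which is maximal at $v$ and at which $f$ occurs. It is projective since $F\neq\Q$. Let $C$ be the curve obtained by adding a $\Gamma_0(v)$-structure, with its two degeneracy maps $\pi_1,\pi_2\colon C\to Y$ of degree $d=Nv+1$, and put $T_v=\pi_{2*}\pi_1^*$. If the level is small enough outside $v$, the following holds.

\medskip
\begin{itemize}
\item[(Y1)] The maps $\pi_i$ are \'etale, and the geometric components of $Y$ have the same genus $g\geq2$.
\item[(Y2)] At $v$, the curve $Y$ has a smooth model, and $C$ has a model finite over it whose special fibre is the reduced union of two copies $C_1$ and $C_2$ of that of $Y$. On $C_i$, the map $\pi_i$ is an isomorphism and the other degeneracy map is purely inseparable. The correspondence given by $C_1$ is Frobenius, up to a central Hecke operator.
\item[(Y3)] At every finite place other than $v$, the curve $Y$ has a proper model over which each $\pi_i$ extends to a finite \'etale covering.
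\end{itemize}

\medskip
For (Y2), see \cite[\S10]{Ca1} and \cite{Ja}. For (Y3), start with a level satisfying (Y1) and (Y2). Then (Y3) holds at almost all places, and it persists by pull-back when the level is made smaller. At each of the remaining places, it holds for a level which is maximal there and at $v$, and small enough elsewhere. This follows from \cite{Ca1} where the quaternion algebra is split, and from \v Cerednik's uniformization \cite{Ce} where it is ramified. We take the intersection of these finitely many levels.

Let $J=\Pic^0(Y)$ and let $\mathrm{pr}\colon J\to J_f$ be the quotient attached to the Galois orbit of $f$. Both $T_v$ and its transpose act by zero on $J_f$. By \cite{Ca2}, the $f$-part of $V_pJ_f\otimes\Qpb$ is a sum of copies of a representation $V_f$, which is $\Ind_L^F\psi$ up to duality and twist. The same holds for the conjugates of $f$. So an open subgroup of $G_F$ acts on $V_pJ_f$ through the two characters of $V_pE$, and by Faltings' theorem $J_f$ is isogenous over $\Qb$ to a power of $E$. In particular $K$ acts on $J_f$ up to isogeny, and we have
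\begin{equation}\label{adjoint}
\End(V_f)^-\cong\Ind_L^F(\psi/\psi^c)=U .
\end{equation}

Define $j\colon Y\to J$ by $j(y)=(2g-2)[y]-\kappa_y$, where $\kappa_y$ is the canonical class of the component of $y$, and extend $j$ additively to divisors. It kills canonical divisors, and by (Y1) it commutes with $T_v$ and its transpose. Choose a rational $1$-form $\omega$ on $Y$ which generates the relative differentials at the generic points of the special fibre at $v$. We put
$$\kappa=\dv\omega,\qquad u=\pi_1^*\omega/\pi_2^*\omega .$$
Then $u$ is a rational function on $C$ with divisor $\pi_1^*\kappa-\pi_2^*\kappa$.

We now work over a large finite extension $F'$ of $Fk'$. Let $a,b\colon J\to E$ be homomorphisms factoring through $J_f$, and let
$$\gamma=(\gamma_1,\gamma_2)=(aj\pi_1,\,bj\pi_2)\colon C\to B .$$
If $\kappa=\sum n_yy$, then $\gamma_*\pi_1^*\kappa=\sum n_y\,[aj(y)]\times(bj)_*T_vy$. The divisor $(bj)_*T_vy$ on $E$ has degree $d$ and sum $bT_vj(y)=0$, so it is linearly equivalent to $d[0]$. Likewise $(aj)_*\kappa$ is equivalent to $(\deg\kappa)[0]$. Hence $\gamma_*\pi_1^*\kappa$ differs from $d(\deg\kappa)[(0,0)]$ by divisors of functions on fibres of the two projections of $B$. By symmetry, so does $\gamma_*\pi_2^*\kappa$. Adding these functions to $\gamma_*(C,u)$ with suitable signs, we obtain an element
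$$z_{a,b}\in\CH^2(B_{F'},1).$$

\begin{lem}\label{flach}
Let $w$ be a finite place of $F'$.
\begin{itemize}
\item[(i)] If $w\nmid v$, then $\partial_wz_{a,b}=0$.
\item[(ii)] There is an endomorphism $\Phi$ of the reduction of $J$ at $v$, defined over the residue field of $v$ and independent of $a$, $b$ and $w$, such that $\partial_wz_{a,b}=e(w/v)\,(b\Phi a^\vee)^-$ for $w\mid v$. It induces an endomorphism $\Phi_f$ of the reduction of $J_f$, which acts on each copy of $V_f$ as a non-zero multiple of Frobenius.
\end{itemize}
\end{lem}

\begin{proof}
The fibres of the projections of $B$ have no middle K\"unneth component. Hence $\partial_wz_{a,b}$ is the antilinear part of
\begin{equation}\label{sum}
\sum_Z\ord_Z(u)\,(\gamma_2|_Z)_*(\gamma_1|_Z)^*\in\End(E_s),
\end{equation}
where $Z$ runs over the normalized components of the special fibre of a normal model of $C$ to which $\gamma$ extends. Only the components of positive genus contribute.

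(i) We are free to enlarge $F'$. By (Y3), we may assume that $Y$ has a semistable model $\mathcal Y$ over which $\pi_1$ and $\pi_2$ extend to finite \'etale coverings $\mathcal C_1$ and $\mathcal C_2$. These are semistable models of $C$, so every $Z$ of positive genus appears on both. For a component $Z'$ of the special fibre of $\mathcal Y$, let $n(Z')$ be the order of $\omega$ along $Z'$. Since the coverings are \'etale, we have
$$\ord_Z(u)=n(\pi_1Z)-n(\pi_2Z).$$
The trace of $\gamma_2$ along $\pi_1$ is the map $y\mapsto bT_vj(y)$, which is zero on $Y$ and hence on each $Z'$. So the sum of the $(\gamma_2|_Z)_*(\gamma_1|_Z)^*$ over the $Z$ with $\pi_1Z=Z'$ vanishes. By transposition, the same is true of the sum over the $Z$ with $\pi_2Z=Z'$. Therefore \eqref{sum} is zero.

(ii) We use the model of (Y2). Along $C_1$ the form $\pi_1^*\omega$ generates the relative differentials, while $\pi_2^*\omega$ vanishes by inseparability. Thus $u$ has a negative order $-n_1$ along $C_1$, and in the same way a positive order $n_2$ along $C_2$. These orders do not depend on $\omega$ and are invariant under the Hecke action away from $v$ on the tower of Shimura curves. This action is transitive on the geometric components at each finite level, so $n_i$ is the same on all components of $C_i$.

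Let $\Phi_i$ be the endomorphism of the reduction of $J$ defined by $C_i$. Formula \eqref{sum} gives the assertion with $\Phi=(2g-2)^2(n_2\Phi_2-n_1\Phi_1)$. Since $\Phi_1+\Phi_2=T_v$ is zero on $J_f$, we have $\Phi_f=-(2g-2)^2(n_1+n_2)\Phi_1$, and we conclude by (Y2).
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{real}]
Choose an isogeny $\theta\colon J_f\to E^h$ over $F'$, and let $a_1,\dots,a_h$ be the components of $\theta\circ\mathrm{pr}$. Let $\lambda=\mathrm{pr}\circ\mathrm{pr}^\vee\colon J_f^\vee\to J_f$, which is an isogeny. The map $x\mapsto\theta^{-1}x(\lambda\theta^\vee)^{-1}$ identifies $G_{F'}$-equivariantly the $h\times h$ matrices over $W_B=\End(V_pE)^-$ with $\End(V_pJ_f)^-$. It sends the matrix $(a_i\Phi a_{i'}^\vee)$ to $\Phi_f$. Note that $\Phi_f$ is antilinear, because $v$ is inert in $L$.

The matrix $(r_p(z_{a_{i'},a_i}))$ thus gives a motivic class in $H^1(F',\End(V_pJ_f)^-(1))$. By Lemma \ref{flach}, it is trivial at the places above $\ell$ which do not divide $v$. At every place above $v$, it is the restriction of the class over $F_v$ which corresponds to $\pm\Phi_f$ under \eqref{kummer}. Its corestriction to $F$ is therefore trivial at the other places above $\ell$, and corresponds to $\pm[F':F]\Phi_f$ at $v$.

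Finally, choose a direct summand $V_f$ and project to $\End(V_f)^-$, which is $U$ by \eqref{adjoint}. The image of $\Phi_f$ is a non-zero multiple of Frobenius. Hence the resulting motivic class spans the line $H^1(F_v,U(1))$.
\end{proof}

\subsection{The case of CM fields}

\begin{pro}\label{CM}
Assume (Odd) or (SC). Let $U=\Ind_K^\Q(\varphi_j\eta)$, where $\eta$ is a character of $\Gal(R/K)$. Every place $w\mid\ell$ of $M$ is attained for $U|_{G_M}$.
\end{pro}

\begin{proof}
We may assume that $U^{G_{M_w}}\neq0$. As $U|_{G_M}$ is the sum of a character and its inverse, $G_{M_w}$ then acts trivially on $U$. The prime $\ell$ is not split in $K$, since at a split prime the local component of $\varphi_j$ has infinite order. Hence the decomposition group of $w$ in $\Gal(M/\Q)$ contains an element $\sigma$ which is non-trivial on $K$.

Let $c$ be the complex conjugation of $M$; it is central. Under (Odd), the group $\Gal(M/\Q)$ is the product of $\langle c\rangle$ and a group of odd order, so we may take $\sigma=c$, and we put $\iota=c$. Otherwise $\iota$ is given by (SC). In both cases the group $\langle\sigma,c,\iota\rangle$ is abelian. We put
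$$F=M^{\langle\sigma,c,\iota\rangle},\qquad F_1=M^{\langle\sigma^2\rangle},$$
and we let $v$ and $v_1$ be the places of these fields below $w$. The field $F$ is totally real, the group $\Gal(F_1/F)$ is killed by $2$, and $v$ is not split in $KF$.

Let $\nu$ be a character of $\Gal(F_1/F)$. Then $U|_{G_F}\otimes\nu$ is dihedral, and we claim that it satisfies (JL). Under (Odd), $F$ has odd degree. Under (SC), the places of $F$ above $q$ are not split in $KF$, because $\iota$ fixes $F$. The inducing character is non-trivial at these places, because its base change to $MR$ is $\varphi_j\circ N_{MR/K}$.

By Proposition \ref{real}, the place $v$ is attained for $\bigoplus_\nu U\otimes\nu=\Ind_{F_1}^FU$. By Shapiro's lemma, $v_1$ is attained for $U|_{G_{F_1}}$. Now $w$ is the only place of $M$ above $v_1$. Moreover the decomposition group at $v_1$ acts trivially on $U$, being generated by $G_{M_w}$ and the square of an element outside $G_K$. So the restriction $H^1(F_{1,v_1},U(1))\to H^1(M_w,U(1))$ is bijective, and $w$ is attained.
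\end{proof}

\begin{proof}[Proof of Theorem \ref{surj}]
Let $\ell$ be the prime below $w$. The representation $\Ind_k^MW$ is a sum of characters $\varphi_j^{\pm1}\eta$ of $G_M$, each of which is a direct summand of a representation considered in Proposition \ref{CM}. By Shapiro's lemma, $w$ is attained for $W|_{G_k}$.

For any large number field $F'$, the space $\Hom_{G_{F'}}(W_B,W)$ is spanned by the $\beta_j$ and their multiples by $\cO_K$, which are correspondences. Taking norms, we see that a motivic class in $H^1(k,V\otimes\Qpb)$ is the regulator of a linear combination of elements of $\CH^2(X_k,1)$ unramified outside $\ell$. By Lemma \ref{boundary}(i), if the class is trivial at the places above $\ell$ other than $w$, this combination lies in $Z_w\otimes\Qpb$. Hence $Z_w\otimes\Qpb$ maps onto $H^1(k_w,V\otimes\Qpb)$, with the same kernel as $\partial_w$. The theorem follows from \eqref{tw} and \eqref{kummer}.
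\end{proof}

\section{Selmer groups and torsion}

In this section we assume (Odd) or (SC), we fix a splitting datum, and $p$ is again an arbitrary prime. The letters $S$, $S_0$ and $S_1$ denote finite sets of rational primes, and also the sets of places above them. We always assume that $S$ and $S_0$ contain $p$, the primes of bad reduction of $X$ and those which ramify in $k'$. We write $G_S$ for the Galois group of the maximal extension of $k$ unramified outside $S$ and infinity, and we put
$$\Sel_S(V)=\{x\in H^1(G_S,V):\ x_w\in H^1_g(k_w,V)\text{ for all }w\mid p\},$$
$$\Sel_S(A)=\{x\in H^1(G_S,A):\ x_w\in L(k_w,A)\text{ for all }w\in S\}.$$
The maximal divisible subgroup of $\Sel_S(A)$ is the image of $\Sel_S(V)$.

\subsection{Auxiliary primes}

\begin{de}
The prime $p$ is admissible if $p\nmid m[k':\Q]$, its ramification index $e$ in $k'$ is less than $p-1$, and no non-zero vector of $T/pT$ is fixed by the squares of all elements of $G_{MR}$.
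\end{de}

\begin{lem}\label{large}
If $p\nmid m$ and $p>2[k':\Q]+1$, then $p$ is admissible.
\end{lem}

\begin{proof}
Over $k'$ we have $T/pT\cong(T_B/pT_B)^r$. By the theory of complex multiplication, an inertia group at $p$ in $G_{k'}$ acts on $T_B/pT_B$ through a character of order at least $(p-1)/e>2$ and its inverse.
\end{proof}

\begin{lem}\label{cheb}
Let $k=MR$. Let $\mathsf T$ be $W$, or let it be $T/pT$ with $p$ admissible. For every $S_0$ there is a set $S_1$ of primes inert in $K$, disjoint from $S_0$, such that a class in $H^1(G_{S_0\cup S_1},\mathsf T)$ which is trivial at all places of $S_1$ is zero.
\end{lem}

\begin{proof}
Such a class lies in the finite-dimensional space $H^1(G_{S_0},\mathsf T)$. So it suffices to show that a cocycle $s$ on $G_{S_0}$ which is locally trivial above all inert primes outside $S_0$ is a coboundary. We work inside the Galois group over $\Q$ of the maximal extension unramified outside $S_0$ and infinity. Let $\Gamma'$ be the subgroup fixing $k'$, and let $\Gamma_\infty\subset\Gamma'$ be the kernel of the action on $\mathsf T$.

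Let $c$ be any complex conjugation. If $\sigma\in c\Gamma'$ is a Frobenius element, then $\sigma^2$ is a Frobenius element of $k$ above an inert prime, and it acts trivially on $\mathsf T$ by Lemma \ref{hecke}. Hence $s(\sigma^2)=0$. By Chebotarev's theorem this holds for all $\sigma\in c\Gamma'$. Taking $\sigma=ch$ with $h\in\Gamma_\infty$, we get $s(chc)=-s(h)$.

Let $\tau\in G_{S_0}$ and apply this to $c$ and to $\tau c\tau^{-1}$. Their product $\gamma=\tau c\tau^{-1}c$ lies in $G_{S_0}$, because $k$ is Galois over $\Q$, and it acts on $\mathsf T$ as $\tau^2$. We obtain
$$\tau^2s(h)=s(\gamma h\gamma^{-1})=s(h).$$
Therefore $s(h)=0$, and $s$ comes from $H^1(G_{S_0}/\Gamma_\infty,\mathsf T)$. This group is zero. Indeed, for $\mathsf T=T/pT$, the group $\Gamma'/\Gamma_\infty$ embeds in $(\cO_K/p)^\times$, so $G_{S_0}/\Gamma_\infty$ has order prime to $p$. For $\mathsf T=W$, the subgroup $\Gamma'/\Gamma_\infty$ is abelian of finite index and contains an element without non-zero fixed vector.
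\end{proof}

\subsection{The Bloch-Kato conjecture for the regulator}

\begin{proof}[Proof of Theorem \ref{thmC}]
We have $H^2(\overline X,\Q_p(2))=(\NS(\overline X)\otimes\Q_p(1))\oplus V$. For the first summand the condition $H^1_g$ at $p$ is empty, and Kummer theory gives
\begin{equation}\label{dec}
H^1(G_S,\NS(\overline X)\otimes\Q_p(1))=(\NS(\overline X)\otimes\cO_{k',S}^\times\otimes\Q_p)^{\Gal(k'/k)}.
\end{equation}
This space is spanned by the regulators of the norms of the elements $(D,x)$, with $D$ a divisor on $X_{k'}$ and $x$ a constant. Thanks to the correspondence $e_X$, it remains to show that the image of $r_p$ spans $H^1_g(k,V)$. It is contained in this space by Remark \ref{line}. For the other inclusion we may assume, by taking norms, that $k=MR$.

The dual Selmer group of $\Sel_S(V)$ consists of classes in $H^1(G_S,W)$ which are in particular trivial at the places of $S$ prime to $p$. By Lemma \ref{cheb} it is zero for $S$ large. As $V$ and $W$ have no global invariants, Poitou-Tate duality and the Euler characteristic formula give
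$$\dim\Sel_S(V)=\sum_{w\in S}\bigl(\dim H^1_g(k_w,V)-\dim H^0(k_w,V)\bigr)-\sum_{w\mid\infty}\dim V .$$
For $w\nmid p$, the local term is $t_w$. For $w\mid p$, it is $r[k_w:\Q_p]+t_w$ by \cite[Proposition 3.8 and Corollary 3.8.4]{BK} and \eqref{tw}, since the tangent space of $V$ is $H^2(X,\cO_X)\otimes k_w$. The infinite places are complex and contribute $r[k:\Q]$ in all. Hence
$$\dim\Sel_S(V)=\sum_{w\in S}t_w .$$
On the other hand, $r_p$ maps $\sum_{w\in S}Z_w$ into $\Sel_S(V)$. By Lemma \ref{boundary}(ii) and Theorem \ref{surj}, the image spans a space of dimension at least $\sum_{w\in S}t_w$. It therefore spans $\Sel_S(V)$, and we conclude by letting $S$ grow.
\end{proof}

\subsection{Finiteness of the torsion}
Theorem \ref{thmA} follows from the next two propositions and Lemma \ref{large}.

\begin{pro}
For every $k\subset MR$ and every prime $p$, the group $\CH_0(X_k)\{p\}$ is finite.
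\end{pro}

\begin{proof}
Write $\mathcal H=H^2(\overline X,\Z_p(2))$. Let $\mathcal P\subset\mathcal N$ be the images of $\CH^2(X_k,1)\otimes\QZ$ and $N(X_k)$ in $H^1(k,\mathcal H\otimes\QZ)$. Since \eqref{edge} has finite kernel, it suffices by \eqref{bloch} to show that $\mathcal N/\mathcal P$ is finite.

Fix $S$ and let $w\notin S$. Every class in $H^1(k_w,\mathcal H\otimes\Q_p)$ is the localization of a linear combination of regulators which is trivial at the other finite places outside $S$. For the N\'eron-Severi part, this follows from \eqref{dec} and the finiteness of the class number of $k'$. For $V$, it follows from Theorem \ref{surj} and Lemma \ref{boundary}(i), after applying $e_X$ and the norm from $MR$ to $k$.

An element of $\mathcal N$ is ramified at finitely many places, and by Lemma \ref{awayp} its localization at $w\notin S$ comes from $H^1(k_w,\mathcal H\otimes\Q_p)$. We deduce that $\mathcal N=\mathcal N_S+\mathcal P$, where $\mathcal N_S=\mathcal N\cap H^1(G_S,\mathcal H\otimes\QZ)$. The group $\mathcal N_S$ is cofinitely generated. Its maximal divisible subgroup has finite index and is the image of a subspace of $H^1(G_S,\mathcal H\otimes\Q_p)$. This subspace lies in $H^1_g$ by Remark \ref{line}, so its image lies in $\mathcal P$ by Theorem \ref{thmC}.
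\end{proof}

\begin{pro}\label{vanish}
If $p$ is admissible, then $\CH_0(X_k)\{p\}=0$ for every $k\subset MR$.
\end{pro}

\begin{proof}
Since $p\nmid[k':\Q]$, we may assume that $k=MR$. Let $z\in N(X_k)$ have image $x\in H^1(k,A)$. Choose $S_0$ outside which $x$ is unramified, let $S_1$ be given by Lemma \ref{cheb} for $T/pT$, and put $S=S_0\cup S_1$. By Corollary \ref{localX}, we have $x\in\Sel_S(A)$.

We claim that $\Sel_S(A)$ is divisible. The Cartier dual of $A[p]$ is $T/pT$. By Poitou-Tate duality and the choice of $S_1$, the first of the maps
$$H^2(G_S,A[p])\to\bigoplus_{w\in S}H^2(k_w,A[p]),\qquad H^1(G_S,A[p])\to\bigoplus_{w\in S_0}H^1(k_w,A[p])$$
is injective and the second is surjective. Let $y\in\Sel_S(A)$. It is divisible by $p$ locally, so the injectivity gives $y=py'$ with $y'\in H^1(G_S,A)$. At $w\in S_0$, the class $y'_w$ differs from an element of the divisible group $L(k_w,A)$ by a class killed by $p$. By the surjectivity we may modify $y'$ so that $y'_w\in L(k_w,A)$ for all $w\in S_0$. At $w\in S_1$ the decomposition group acts trivially on $T$ by Lemma \ref{hecke}. Hence $H^1(k_w,A)\cong(k_w^\times\otimes\QZ)^{2r}$ is divisible, and so equal to $L(k_w,A)$. Thus $y'\in\Sel_S(A)$, as claimed.

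It follows that $x$ comes from $\Sel_S(V)$, hence from $\CH^2(X_k,1)\otimes\QZ$ by Theorem \ref{thmC}. Subtracting such an element from $z$, we may assume that $z$ comes from $H^1(k,\NS(\overline X)\otimes\mu_{p^\infty})$. As $p\nmid[k':k]$, this group is the corestriction of $\NS(\overline X)\otimes k'^\times\otimes\QZ$, so $z$ again comes from $\CH^2(X_k,1)\otimes\QZ$. We conclude by \eqref{bloch}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFermat}]
Here $K=\Q(i)$. The character $\varphi_1$ is unramified outside $2$, where the surface has good reduction. It cannot be unramified everywhere, since its infinity type takes the value $-1$ on the unit $i$. So it is ramified at $1+i$.

Let $M_0$ be the Galois closure of $k$, and take $M=M_0K$, $R=K$ and $q=2$. Then $\Gal(M/\Q)=\Gal(M_0/\Q)\times\Gal(K/\Q)$. The second factor is the inertia group at $2$, and we let $\iota$ be its generator. Since $M/K$ is unramified above $2$, the character $\varphi_1\circ N_{M/K}$ is still ramified at all places above $2$. Thus (SC) holds.
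\end{proof}

\subsection{Uniform bounds}

\begin{proof}[Proof of Theorem \ref{thmB}]
We apply Proposition \ref{vanish} with $M=R=K$.

(i) By a theorem of Shafarevich \cite{Sh}, the singular K3 surfaces over $\Q$ fall into finitely many isomorphism classes over $\Qb$. In each class we fix a surface $X_0$ over $\Q$ and a splitting datum for it. Let $X$ be another surface in the class of $X_0$. The finite subgroups of $\mathrm{GL}_{20}(\Z)$ have bounded order, so Galois acts trivially on both N\'eron-Severi groups over a field of bounded degree. Over this field, the set of isomorphisms $\overline X\to\overline X_0$ inducing a given map on the N\'eron-Severi groups is Galois stable. It has at most $6$ elements, since an automorphism of a K3 surface is determined by its action on $H^2$, and $T(X)$ has at most $6$ Hodge isometries. Hence $X$ and $X_0$ become isomorphic over a field of bounded degree. So $X$ has a splitting datum with the same $m$ and with $[k':\Q]$ bounded, and Lemma \ref{large} applies.

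(ii) Let $X_0$ be the Fermat quartic, let $C$ be the curve $x^4+y^4=z^4$, and let $\zeta^4=-1$. As in \cite{SK}, we consider the rational map of degree $4$
$$\rho\colon C\times C\dashrightarrow X_0,\qquad ((x:y:z),(x':y':z'))\mapsto(xz':yz':\zeta x'z:\zeta y'z).$$
The quotient of $C$ by $z\mapsto-z$ is the elliptic curve $E\colon y^2=x^3-4x$, which has good reduction outside $2$. Let $\pi\colon C\times C\to B$ be the quotient map. The two involutions descend to $X_0$, where they fix the holomorphic $2$-form and hence $T(X_0)$. So $\pi_*\rho^*$ and $\rho_*\pi^*$ induce maps between $T(X_0)$ and $T(B)$ whose composites are $16$. The lattice $\NS(\overline X_0)$ is generated by lines defined over $\Q(\zeta)$ and has discriminant $-64$ (see \cite{SSL}), and $\NS(\overline B)$ has discriminant $-4$. Composing with $64e_{X_0}$ and $4e_B$, we obtain correspondences as in Definition \ref{datum}, with $m$ a power of $2$.

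Let $p$ be odd and choose $n\in\{3,5\}$ different from $p$. We take
$$k'=\Q(\zeta,a_0^{1/4},\dots,a_3^{1/4},E[n]).$$
Over this field $X\cong X_0$ and $E$ has good reduction everywhere. Its degree is a power of $2$. The ramification index $e$ of $p$ divides $4$, and $e=1$ if $p\nmid a_0a_1a_2a_3$. Thus $e<p-1$ in all the cases of the statement.

It remains to check the last condition of admissibility. As a $G_K$-module, $T$ is the twist of $T_B$ by a character $\chi$ of $\Gal(k'/K)$ with values in $K^\times$, hence in $\mu_4$. An inertia group at $p$ acts on $T_B/pT_B$ through $\vartheta^{\pm1}$, where $\vartheta$ has order $p-1$ if $p$ splits in $K$ and $p+1$ otherwise. If $p\geq7$, then $\vartheta^4\neq1$. If $p\in\{3,5\}$ and $e=1$, then $\vartheta$ has order $4$ and $\chi$ is unramified at $p$. In both cases $(\vartheta\chi)^2\neq1$, so $p$ is admissible.
\end{proof}

\begin{thebibliography}{SSvL}

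\bibitem[AS]{AS} M. Asakura and S. Saito, \emph{Surfaces over a $p$-adic field with infinite torsion in the Chow group of $0$-cycles}, Algebra Number Theory 1 (2007), 163--181.

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem[Ca1]{Ca1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Ca2]{Ca2} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ce]{Ce} I. V. \v Cerednik, \emph{Uniformization of algebraic curves by discrete arithmetic subgroups of $\mathrm{PGL}_2(k_w)$ with compact quotients}, Math. USSR Sb. 29 (1976).

\bibitem[CP]{CP} F. Charles and A. Pirutka, \emph{Finitude uniforme pour les cycles de codimension $2$ sur les corps de nombres}, arXiv:2207.05805.

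\bibitem[CTR]{CTR} J.-L. Colliot-Th\'el\`ene and W. Raskind, \emph{Groupe de Chow de codimension deux des vari\'et\'es d\'efinies sur un corps de nombres: un th\'eor\`eme de finitude pour la torsion}, Invent. Math. 105 (1991).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and A. Skorobogatov, \emph{The Brauer-Grothendieck group}, Springer, 2021.

\bibitem[Fl]{Fl} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).

\bibitem[Hu]{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Ja]{Ja} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. 116 (1999).

\bibitem[Ki]{Ki} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.

\bibitem[La]{La} A. Langer, \emph{$0$-cycles on the elliptic modular surface of level $4$}, Tohoku Math. J. 50 (1998), 291--302.

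\bibitem[LR]{LR} A. Langer and W. Raskind, \emph{Torsion zero-cycles on the self-product of a CM elliptic curve}, J. reine angew. Math. 516 (1999).

\bibitem[LS]{LS} A. Langer and S. Saito, \emph{Torsion zero-cycles on the self-product of a modular elliptic curve}, Duke Math. J. 85 (1996).

\bibitem[Mi]{Mi} S. Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. 67 (1992).

\bibitem[Ot]{Ot} N. Otsubo, \emph{Selmer groups and zero-cycles on the Fermat quartic surface}, J. reine angew. Math. 525 (2000).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[SS]{SS} S. Saito and K. Sato, \emph{A $p$-adic regulator map and finiteness results for arithmetic schemes}, Doc. Math., Extra Volume Suslin (2010); arXiv:math/0612081.

\bibitem[Sal]{Sal} P. Salberger, \emph{Torsion cycles of codimension $2$ and $l$-adic realizations of motivic cohomology}, S\'eminaire de Th\'eorie des Nombres, Paris 1991--92, Birkh\"auser, 247--277.

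\bibitem[SSvL]{SSL} M. Sch\"utt, T. Shioda and R. van Luijk, \emph{Lines on Fermat surfaces}, J. Number Theory 130 (2010).

\bibitem[Se]{Se} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic number fields (Durham, 1975), Academic Press, 1977.

\bibitem[Sh]{Sh} I. R. Shafarevich, \emph{On the arithmetic of singular K3-surfaces}, Algebra and analysis (Kazan, 1994), de Gruyter, 1996.

\bibitem[SI]{SI} T. Shioda and H. Inose, \emph{On singular K3 surfaces}, Complex analysis and algebraic geometry, Iwanami Shoten, 1977.

\bibitem[SK]{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, Tohoku Math. J. 31 (1979).

\bibitem[Su]{Su} A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987).

\bibitem[Wa]{Wa} H. Wang, \emph{Flach system on quaternionic Hilbert-Blumenthal surfaces and distinguished periods}, arXiv:2303.16703.

\end{thebibliography}

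\end{document}
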